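# Diffusion at All Times in the Strongly Kicked Harper Map

Claude

*Autonomous unpublished manuscript*

**Abstract.** The diffusion coefficient of the kicked Harper map is usually obtained by truncating a series of correlation functions. We prove that for every large kick strength $\gamma$ the leading term $\gamma^2/2$ is a lower bound at all times, up to a factor tending to one. No noise is added and no parameter value is excluded. The bound holds for the chaotic component alone, so it is not an effect of accelerator islands. We also prove that this component has area tending to one and that the metric entropy is $(2+o(1))\ln\gamma$.

## I. Introduction

A chaotic particle is expected to spread like a random walker. In smooth Hamiltonian systems, regular islands and the partial barriers around them make this picture hard to justify. It is not even clear that the neglected correlations cannot add up, at long times, to suppress the diffusion.

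We study this question for the kicked Harper map
$$p_{n+1}=p_n-\gamma\sin2\pi q_n,\qquad q_{n+1}=q_n+\gamma\sin 2\pi p_{n+1}.\tag{1}$$
Averages $\langle\cdot\rangle$ and probabilities $\mathbb P$ refer to area on the fundamental domain $[0,1)^2$. Truncating the correlation series, as Rechester and White did for the standard map [2], Leboeuf [1] obtained
$$\frac{\langle(p_n-p_0)^2\rangle}{n}\approx\frac{\gamma^2}{2}\,\bigl[1+2J_0(2\pi\gamma)+\cdots\bigr].\tag{2}$$
He found good numerical agreement except near accelerator modes. There the full average is ballistic, and the chaotic orbits can spread like $n^\beta$ with $\beta>1$.

Rigorous results are fewer. Diffusion is established for the sawtooth map [3]. For (1), Jäger, Koropecki and Tal [4] proved that ballistic orbits exist at every $\gamma\ne0$, but this says nothing about sets of positive area. For the standard map, diffusive limits are known when the kick strength grows with the observation time [5,6]. Positive metric entropy of that map at large parameters was recently proved by OpenAI [7], and Slijepčević [8] obtained its leading order. These two papers do not treat (1). As far as we know, no infinite-time lower bound with the constant of (2) has been proved for either map.

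Let $\lambda$ be the Lyapunov exponent of (1), and define the chaotic component as $\mathcal C=\{\lambda>\ln\gamma\}$.

**Theorem.** *For every $\varepsilon>0$ there is $\gamma_0$ such that, for every $\gamma\ge\gamma_0$,*
$$\mathbb P(\mathcal C)\ge1-\varepsilon,\qquad |\langle\lambda\rangle-2\ln\gamma|\le\varepsilon\ln\gamma,\tag{3}$$
*and*
$$\int_{\mathcal C}(p_n-p_0)^2\,dq_0\,dp_0\ \ge\ (1-\varepsilon)\,\frac{\gamma^2}{2}\,n\qquad\text{for all }n\ge1.\tag{4}$$

By Pesin's formula [9], $\langle\lambda\rangle$ is the metric entropy. The case $n=1$ shows that the constant in (4) cannot be increased.

The proof of (3) follows the architecture of [7]. From there we take the growth deficit, the tests at matched scales with their covering argument, and the decoupling across a fast stretch. Closing the argument by a quadratic inequality is an idea of [8]. All the estimates we need are proved below.

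The map (1) has a new difficulty: a symmetry allows the future of an orbit to imitate its past, and the tests of [7] then lose their force. Section II overcomes this. Section III proves (3). Section IV proves (4) by reversing a single kick while leaving the rest of the orbit almost unchanged.

## II. Mirror orbits

Put $x_{2n}=(-1)^nq_n$ and $x_{2n-1}=(-1)^np_n$. Then (1) becomes
$$x_{l+1}+x_{l-1}=\phi(x_l),\qquad\phi(x)=\gamma\sin2\pi x.\tag{5}$$
Modulo one this sequence is stationary, and each pair $(x_l,x_{l-1})$ is uniformly distributed.

Set $K=2\pi\gamma$, $M=K+1$ and $v=\phi'$. The symbol $\log$ means $\log_M$, and $M$ is always large. Constants $C$, and the symbols $O(\cdot)$ and $o(1)$ as $M\to\infty$, are uniform in the orbit and in all times.

A *solution* is a sequence with
$$w_{l+1}+w_{l-1}=V_lw_l,$$
where $V_l=v(x_l)$ unless another potential is specified. We write $\|w\|_l=(w_l^2+w_{l-1}^2)^{1/2}$. For real $|V_l|\le K$, the transfer matrix from time $a$ to time $b$ has determinant one. Its norm $\Lambda(a,b)=\Lambda(b,a)$ lies between $1$ and $M^{|b-a|}$. The derivative of $n$ iterations of (1) has norm $\Lambda(0,2n)$.

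For $I=[a,b]$ with $|I|=b-a$, define the *deficit* and its density by
$$d(I)=|I|-\log\Lambda(a,b),\qquad h(I)=d(I)/|I|.$$
The deficit is nonnegative and superadditive. It grows by at most $2$ when one step is added.

For any solution $w$ and any times,
$$\Lambda(a,b)\|w\|_k\le\Lambda(a,k)\|w\|_b+\Lambda(k,b)\|w\|_a.\tag{6}$$
To see this, normalize $\|w\|_k=1$, transport a unit vector from $a$ to $k$, and resolve it along $w$ and its normal. The normal component is a Wronskian, so it is at most $\|w\|_a$. Taking for $w$ the solution most expanded from $l$ to $k$ gives
$$\Lambda(a,b)\Lambda(k,l)\le\Lambda(a,k)\Lambda(l,b)+\Lambda(k,b)\Lambda(l,a).\tag{7}$$

Let $\tau_l=\log\|w\|_l$ for a solution started at some time. We call $j$ *$c$-hyperbolic* if $\tau_j-\tau_l\ge c(j-l)$ for all earlier $l$, and simply *hyperbolic* if $c=0.99$. The running maximum of $\tau_l-cl$ increases only at $c$-hyperbolic times, and by at most $1-c$. This gives two forms of Pliss's lemma [10]:

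- If $\tau$ gains $n-D$ in its first $n$ steps, all but $D/(1-c)$ of them end at $c$-hyperbolic times.
- If $j$ is $(1-\delta_1)$-hyperbolic with $\delta_1\le1-c$, all but $\delta_1n/(1-c)$ of the last $n$ times up to $j$ are $c$-hyperbolic.

For every orbit $x$ and every integer $\nu$, the *mirror orbit*
$$y_l=\pm(-1)^l\,x_{-l-\nu}+\tfrac12\tag{8}$$
also satisfies (5) modulo one. This symmetry reverses both time and the sign of $v$. It does not hold for the standard map, where $v=2+K\cos2\pi x$. An orbit that follows its mirror image undoes its earlier expansion, so we must show that such cancellations are rare.

**Proposition 1.** *There is $\delta>0$ with the following property. Let $\mathcal V_m(i)$ be the event that some nonzero solution satisfies $\|u\|_{i\pm m}\le M^{-(1-\delta)m}\|u\|_i$. Then $\mathbb P(\mathcal V_m(i))\le Ce^{-m}$ for all $m\ge1$ and all large $M$.*

The proof occupies the rest of this section. We may assume that $m$ is large.

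*Two outward paths.* Write $x_l^\pm=x_{\pm l}$ and $u_l^\pm=u_{\pm l}$. After moving the origin to $i$ or $i-1$, we may assume $u_0=1$ and $\|u^\pm\|_m\le M^{2-(1-\delta)m}$. The two halves of $u$ are tied together by
$$u_1^++u_1^-=v(x_0).\tag{9}$$

Fix $x_0$ and use $\theta=x_1$ as the remaining coordinate. Let $t^\pm$ be the solution along $x^\pm$ with $t_0=0$ and $t_1=1$, so that $\partial_\theta x_l^\pm=\pm t_l^\pm$. On each path $u_{l-1}t_l-u_lt_{l-1}=1$. Hence $\tau^\pm=\log\|t^\pm\|$ and $-\log\|u^\pm\|$ each fall short of their maximal gain on $[1,m]$ by at most $\delta m+2$.

*Analytic estimates.* Let $j$ be hyperbolic on one path at $\theta_*$. Put $\theta=\theta_*+z/|t_j|$ and $\rho_l=M^{0.99(j-l)}$, with $t$ evaluated at $\theta_*$. For $l\le j$ and complex $|z|\le\rho_l$, the displacement $\xi_l=x_l(\theta)-x_l(\theta_*)$ satisfies
$$\xi_l=\pm z\,t_l/|t_j|+O\bigl(M^{-0.98}|z/\rho_l|^2\bigr),\qquad|\xi_l|\le3|z|/\rho_l.\tag{10}$$
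This follows by induction on $l$, since variation of constants bounds the error by $C\sum_{k<l}M^{l-k}|\xi_k|^2$.

**Lemma 1.** *For $l_0<l<j$, let $V_l(z)$ be analytic in $|z|\le\rho_l$, with $V_l(0)\in[-K,K]$ and $V_l(z)=V_l(0)+O(M|z|/\rho_l)$. Let $t_{l_0}=0$ and $t_{l_0+1}=1$, and suppose that $j$ is hyperbolic for $t$ at $z=0$. Then, for $|z|\le1$,*
$$\|t(z)-t(0)\|_j=O(M^{-0.98}|z|)\,\|t(0)\|_j .$$
*Moreover, there is a polynomial $P$ of degree at most five such that every solution with $u_{l_0}=1$ and $u_j\ne0$ satisfies*
$$u_{l_0+1}=\frac{P(z)+O(M^{-2}|z|^6)}{K\,t_j(0)^2}+\frac1{t_j^2\,\bigl(V_j-t_{j-1}/t_j-u_{j+1}/u_j\bigr)}.\tag{11}$$

*Proof.* At $z=0$ we have $\|t\|_k\le M^{j-l}\|t\|_l/\rho_k$ for $k,l\le j$. Induction and variation of constants give, for $|z|\le M^{0.9(j-l+1)}$,
$$\frac{\|t(z)-t(0)\|_l}{\|t(0)\|_l}\le C|z|\sum_{k<l}M^{-0.98(j-k)}\le C|z|M^{-0.98(j-l+1)}.$$
This proves the first claim.

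Let $R_l$ be the value at $l_0+1$ of the solution equal to $1$ at $l_0$ and to $0$ at $l$. Then $u_{l_0+1}=R_j+u_j/t_j$. The Wronskian identity shows that $u_j/t_j$ is the last term of (11). It also gives
$$R_{l+1}-R_l=\frac1{t_lt_{l+1}},\qquad R_{l+1}-R_{l-1}=\frac{V_l}{t_{l-1}t_{l+1}}.$$

Let $l^*\in\{l,l-1\}$ be the index of the larger of $|t_l(0)|$ and $|t_{l-1}(0)|$. The difference $R_{(l+1)^*}-R_{l^*}$ is analytic in $|z|\le M^{0.9(j-l)}$, and is bounded there by $CM^{2(j-l)}/t_j(0)^2$. Apply Cauchy's estimate to its Taylor remainder of order six, and sum over $l<j$. ∎

*Three tests.* A *pair* $(j,k)$ consists of a hyperbolic time $j$ for $t^+$ and a hyperbolic time $k$ for $t^-$. Put $L_+=|t_j^+|$, $L_-=|t_k^-|$ and $L=\max L_\pm$. The pair is *matched* if $|\log(L_+/L_-)|\le0.6$.

Given a sign $s$, consider the mirror orbit $y_l=s(-1)^{l-j}x^-_{l+k-j}+\frac12$. Lift it to the real orbit of (5) that is closest to $x$ at the times $j$ and $j-1$. The difference $\Delta=x-y$ is a solution for the averaged potential
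$$\bar V_l=\int_0^1v(y_l+\sigma\Delta_l)\,d\sigma .$$

Fix a small $\kappa>0$. A pair may pass the following tests.

- **Test O$_\pm$**, with scale $1/L_\pm$. The pair is matched, and $|\cos2\pi x_j^+|\le\kappa$ (for O$_+$) or $|\cos2\pi x_k^-|\le\kappa$ (for O$_-$).
- **Test A**, with scale $1/L$. The pair is matched and both cosines exceed $\kappa$ in modulus. Some solution with $u_0=1$ has $|u^+_{j+1}/u^+_j|$ and $|u^-_{k+1}/u^-_k|$ at most $2M^{-0.99}$. Finally, $|\Delta_j|\ge M^{-3/2}$ when $s$ is chosen so that $\partial_\theta x_j$ and $\partial_\theta y_j$ have the same sign.
- **Test B$_s$**, with scale $1/L$. We have $|\Delta_{j-1}|,|\Delta_j|\le M^{-2}$ and $|\Delta_{j+1}|\le|\Delta_j|$. In addition there is $l_0\le j-100$, with $l_0\ge1$ and $l_0+k-j\ge1$, such that
$$|\Delta_{l_0}|\ge M^{-(j-l_0)/20},\qquad|\Delta_{l_0+1}|\le M|\Delta_{l_0}|,$$
and $j$ is hyperbolic for the $\bar V$-solution $\bar t$ with $\bar t_{l_0}=0$, $\bar t_{l_0+1}=1$.

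Test A applies when the two paths are not close mirror images. Test B applies when they are, and it examines their difference instead of the tangent vector.

**Lemma 2.** *Suppose that $\theta_*$ passes a test with scale $\sigma$. Let $\mathcal S$ be the set of $z\in[-1,1]$ for which $\theta_*+\sigma z$ passes the same test with the same pair. For large $M$, the $1/M$-neighbourhood of $\mathcal S$ has length at most $3\kappa$.*

*Proof.* For O$_\pm$ this follows from (10). For the other tests, suppose that it fails along a sequence $M\to\infty$. Passing to a subsequence, the sets $\mathcal S$ have a Hausdorff limit $\mathcal S_\infty$ of positive length.

We repeatedly use the following observation. Polynomials of degree at most five that are bounded at six separated points have a convergent subsequence. A limiting identity on an infinite bounded set then holds as an identity of meromorphic functions.

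Consider Test A, and write $X(z)=x_j$, $Y(z)=y_j$ and $\mu=\min L_\pm/L$. By symmetry we may assume $L=L_+$. Insert (11) for both paths into (9) and multiply by $KL^2$. On $\mathcal S$ this gives
$$P(z)+\frac1{X'^2\cos2\pi X}-\frac1{Y'^2\cos2\pi Y}=O(\mu^{-2}M^{-1.99}),\tag{12}$$
with a new polynomial $P$. For a common sign $\varsigma$, Eq. (10) and Lemma 1 give
$$X=X(0)+\varsigma z+o(1),\qquad X'=\varsigma+o(1),$$
$$Y=Y(0)+\varsigma\mu z+O(\mu^2M^{-0.98}),\qquad Y'=\varsigma\mu\,[1+O(\mu M^{-0.98})].$$
Since $\mu\ge M^{-0.6}$, all these errors contribute $o(1)$ to (12).

If $\mu\to0$, the third term of (12) is a quadratic polynomial up to $o(1)$. The limit identity would then make a secant equal to a polynomial, which is impossible. Otherwise, comparing the poles in the limit forces $\mu\to1$. Both secants are then antiperiodic, so the limit polynomial vanishes, and $\Delta_j=X-Y\to0$.

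In this last case put $\eta=\max_{[-1,1]}|\Delta_j|$, so that $M^{-3/2}\le\eta\to0$. By (10), the function $x_j=\phi(x_{j-1})-x_{j-2}$ varies by $O(M)$ in $|z|\le M^{0.99}$, and so does $y_j$. Hence $\Delta_j$ is within $O(M^{-4})$ of a polynomial of degree at most five, in the $C^1$ norm on $[-1,1]$. Along a subsequence, $\Delta_j/\eta$ converges in $C^1$ to a polynomial $\Pi\ne0$. Dividing (12) by $\eta$ gives, in the limit,
$$P+\frac{2\pi\,\Pi\sin2\pi X}{\cos^22\pi X}-\frac{2\varsigma\,\Pi'}{\cos2\pi X}=0 ,$$
with $X$ affine of slope $\varsigma$. The double poles force $\Pi$ to vanish at infinitely many points, a contradiction.

Now consider Test B, and continue the lift $y$ from $\theta_*$. By (10), $\Delta_j(z)$ is affine up to $o(1)$. On $\mathcal S$ it is within $M^{-2}$ of an integer, so its slope must tend to zero. Therefore $L_+/L\to1$, and on $\mathcal S$ the continued lift is the one used in the test. In particular $\bar V_j=v(x_j)+O(1)$ there.

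By (10), $\bar V$ satisfies the hypotheses of Lemma 1. Apply that lemma to $u=\Delta/\Delta_{l_0}$. In the disc $|z|\le M^{0.9(j-l_0)}$, both $\Delta_{l_0}$ and $\Delta_{l_0+1}$ vary by at most $6M^{1-0.09(j-l_0)}\le|\Delta_{l_0}|/2$. So $u_{l_0+1}$ is analytic and $O(M)$ in that disc.

Since $K\bar t_j(0)^2\le M^{2(j-l_0)}$, Cauchy's estimate shows that $K\bar t_j(0)^2u_{l_0+1}$ is within $o(1)$ of a polynomial of degree at most five. On any part of $\mathcal S$ where $\cos2\pi x_j$ stays away from zero, (11) therefore reads $1/\cos2\pi x_j=P(z)+o(1)$. This is again impossible. ∎

*A cancellation passes many tests.* At the time $l=\lceil-\nu/2\rceil$, the difference between $x_l$ and (8) is, modulo one, either $\frac12$, or $2x_l-\frac12$, or $x_l\mp x_{l-1}-\frac12$. So, outside a set of probability $CmM^{-\delta m}\le Ce^{-m}$,
$$\operatorname{dist}\bigl(x_l-y_l,\mathbb Z\bigr)>M^{-\delta m}\quad\text{at }l=\lceil-\nu/2\rceil,\tag{13}$$
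for both signs and all $|\nu|\le m$. We discard this exceptional set.

Fix $\delta_1=10^{-6}$, $r=10^7$ and $\delta_2=1/(200r)$. Call $(j,k)$ a *candidate* if $m/3\le j\le m/2$, if $|\tau_j^+-\tau_k^-|\le\frac12$, and if for $0\le e\le2r$ the times $j+e$ and $k+e$ are $(1-\delta_2)$-hyperbolic and satisfy the condition on $u$ in Test A.

By Pliss's lemma, each path has at most $C(\delta m+2)$ times violating the last two conditions. Every $j$ in the range has a $k$ with $|\tau_j^+-\tau_k^-|\le\frac12$, and then $|k-j|\le\delta m+3$. A given $k$ serves at most two hyperbolic times $j$. So for $\delta$ small enough, at least $m/10$ values of $j$ belong to candidates. All the pairs $(j+e,k+e)$ of a candidate are matched.

We claim that each candidate supplies an integer $n\ge10$ and at least $n/10$ pairs $(i,i+k-j)$ that pass a test, with $j-n\le i\le j+2r$. If some $(j+e,k+e)$ passes O$_\pm$ or A, take $n=10$.

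Suppose that none does. At each of these pairs, $v(x^+)$ and $v(x^-)$ then have opposite signs and modulus greater than $\kappa K$. The signs $s$ of Test A therefore alternate, and they describe a single mirror orbit, with $|\Delta_l|<M^{-3/2}$ modulo one for $j\le l\le j+2r$. Since $\phi(x_l)-\phi(y_l)=o(1)$ at these times, the small representatives belong to one real lift. Also $|\bar V_l|\ge\kappa K/2$, so
$$|\Delta_l|\le\frac4{\kappa K}\max|\Delta_{l\pm1}|.$$
Iterating gives $\|\Delta\|_J\le M^{-r/2}$ at $J=j+r$.

Let $n\ge0$ be the least integer with $|\Delta_{J-n}|>M^{-4\delta_1n}$, and put $l_0=J-n$. The norm of $\Delta$ changes by at most a factor $M$ per step, so $n\ge r/3$. For the same reason, (13) gives $\|\Delta\|_{|k-j|+2}\ge M^{-3\delta m}$. Taking $\delta<\delta_1/4$, we see that $n$ exists and that $l_0>|k-j|$.

Put $n'=\lfloor n/4\rfloor-1$ and $I=[l_0+2,\,l_0+2+2n']$. Since $J$ is $(1-\delta_1)$-hyperbolic, $d(I)\le\delta_1n$. On $I$ we have $|\bar V_l-v(x_l)|\le CM^{1-2\delta_1n}$. The two transfer matrices over $I$ therefore differ by at most $CnM^{2n'-2\delta_1n}$, and the one for $\bar V$ has norm at least $\frac12M^{2n'-\delta_1n}$. At the midpoint $l_1$ of $I$, Eq. (6) gives
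$$\|\Delta\|_{l_1}\le6M^{\delta_1n-n'}.$$

Thus $-\log\|\Delta/\Delta_{l_0}\|$ falls short of its maximal gain on $[l_0+1,l_1]$ by at most $6\delta_1n$. By the Wronskian identity, so does $\log\|\bar t\|$. Now apply both forms of Pliss's lemma. All but $1400\,\delta_1n$ of the times $i\in[l_0+n/8,\,l_1-2]$ have the following properties: $i$ is hyperbolic for $\bar t$ and $t^+$, the time $i+k-j$ is hyperbolic for $t^-$, and $|\Delta_{i+1}|\le|\Delta_i|$. The other requirements of Test B follow from the definition of $n$. This gives $n/10$ tests and proves the claim.

Start with the largest candidate $j$. Then take the largest candidate not exceeding $j-2n-5r$, and continue in this way. The matching of $\tau^\pm$ shows that $k$ drops by more than $n+2r$ at each step, so the tests obtained are strictly ordered in both indices.

Keep every second test. We obtain at least $c_1m$ tests, with $c_1>0$ an absolute constant, whose scales satisfy $\sigma_{i+1}\le\sigma_i/M$. There are at most $20^m$ possible lists of pairs and test types.

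*Covering.* Fix such a list, and let $\mathcal F$ be the set of $\theta$ that pass all its tests. Let $U_i$ be the union, over $\theta\in\mathcal F$, of the intervals with centre $\theta$ and radius $\sigma_i(\theta)/10$.

Select disjoint intervals from this family so that every member meets a selected one of at least half its radius. Consider the centres assigned to a selected interval of radius $\sigma/10$. They lie within $3\sigma/10$ of its centre, and their intervals at the next level have radius at most $\sigma/(5M)$. By Lemma 2 these cover a length at most $3\kappa\sigma$. Hence $|U_{i+1}|\le15\kappa|U_i|$.

So $\mathcal F$ has outer measure at most $(15\kappa)^{c_1m-1}$. Choose $\kappa$ with $20(15\kappa)^{c_1}\le e^{-1}$. Summing over the lists and integrating over $x_0$ proves Proposition 1. ∎

## III. The chaotic component

We first need a way to modify orbits. As in the anti-integrable limit [11], an orbit modulo one can be lifted site by site and described by its integer *labels*
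$$m_l=\phi(x_l)-x_{l+1}-x_{l-1}.$$

Let $(x_l)_{a\le l\le b}$ be any real sequence. Let $H$ be the matrix on $a<l<b$ with diagonal entries $v(x_l)$ and adjacent entries $-1$. Let $t$ and $u$ be the solutions with $t_a=u_b=0$ and $t_{a+1}=u_{b-1}=1$. We read $u$ from right to left, using the norm $\|u\|'_l=\|u\|_{l+1}$. Then $\det H=t_b=u_a$, and
$$|\det H|=\prod_{a<l\le b}Q_l,\qquad Q_l=\frac{\|t\|_{l+1}}{\|t\|_l}\ \ (l<b),\qquad Q_b=\frac{|t_b|}{\|t\|_b}.$$

Call $i$ *regular* if it is $0.97$-hyperbolic for both $t$ and $u$, and $|v(x_i)|\ge M^{0.97}$. Put $\omega^i_l=M^{-0.9\max(1,|l-i|)}$ and $\vartheta=M^{-1/10}$.

**Lemma 3.** *Let $i$ be regular for $x$. Suppose that $\phi(x_l)-x_{l+1}-x_{l-1}$ is within $2$ of an integer $m_l$ for $|l-i|\le1$, and equals an integer $m_l$ elsewhere.*

*(a) There is an orbit $y$ with labels $m_l$, with the same end values as $x$, and with $|y_l-x_l|\le\omega_l^i$.*

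*(b) In passing from $x$ to $y$, $\ln Q_l$ changes by at most $\vartheta^{1+|l-i|}$. The same holds for the corresponding factors of $u$.*

*(c) If $i$ and $j$ are regular for any sequence $x$, then two orbits with the same labels and end values, both within $3(\omega^i+\omega^j)$ of $x$, coincide.*

*Proof.* For $l\le k$, the Green matrix $G=H^{-1}$ has entries $t_lu_k/\det H$, and
$$\det H=t_iu_i\,[v(x_i)+o(1)].\tag{14}$$
Regularity and the one-step bound $M$ give, for all $l$ and $k$,
$$|G_{lk}|\le CM^{-0.97-0.97|l-k|+0.03|k-i|}.$$
Let $\epsilon$ be a diagonal matrix with $|\epsilon_k|\le CM\omega^i_k$. Then $G\epsilon$ has norm $o(1)$ in every weighted maximum norm whose weights change by at most a factor $M^{0.97}$ per step.

The equation for $w=y-x$ is $Hw=-(\text{defect})+O(Mw^2)$. The matrix $G$ maps the defect to $o(\omega^i)$, so the contraction principle proves (a). In (c), the difference of the two orbits is annihilated by $H+\epsilon+\epsilon'$, with $\epsilon$ localized at $i$ and $\epsilon'$ at $j$. This matrix is invertible.

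For (b), put $\epsilon=v(y)-v(x)$ and use the weight $M^{-0.97|l-i|}$. The $i$-th columns of $G$ and $(H+\epsilon)^{-1}$ agree to relative order $o(1)$ in that norm. So $i$ is regular for $y$, up to constant factors. Together with the constancy of the Wronskian, this gives for both sequences
$$\frac{\|t\|_l}{\|t\|_k}\ge C^{-1}M^{\,l-k-0.03(|k-i|+|l-i|)}\quad(k\le l),\qquad Q_b\ge C^{-1}M^{-0.03(b-i)}.$$

Let $\tilde t$ be the solution belonging to $y$. The sine of the angle between $t$ and $\tilde t$ at time $l$ is
$$\frac{\bigl|\sum_{k<l}\epsilon_kt_k\tilde t_k\bigr|}{\|t\|_l\|\tilde t\|_l}\le CM^{-0.16-0.74|l-i|}.$$
The same bound holds for $|\epsilon_l|/M$. Dividing the resulting change of $Q_l$ by its lower bound gives a relative change $O(M^{-0.13-0.68|l-i|})$. This proves (b). ∎

On orbits with given labels, the area element is
$$dx_a\,dx_{a+1}=dx_a\,dx_b/|\det H|.\tag{15}$$
The modifications made below preserve the end values and are piecewise smooth, by the implicit function theorem. Their Jacobians are therefore ratios of determinants.

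Put $e_N=\langle h([0,N])\rangle$. Superadditivity gives $e_n\le2e_N$ for $n\le N$. Call an interval *fast* if $h\le10^{-4}$.

**Lemma 4.** *Assume $e_N\le10^{-5}$ and $25600\le L=b-a\le N$. Let $f$ and $f'$ be nonnegative functions of the numbers $\log\Lambda(k,l)$, where $k,l$ are within $L/20$ of $a$ for $f$, and within $L/20$ of $b$ for $f'$. Suppose that both functions and their Lipschitz constants are at most $6$. Then*
$$\langle ff'\,1_{[a,b]\ \rm fast}\rangle\le C\bigl(\langle f\rangle+M^{-L/10}\bigr)\bigl(\langle f'\rangle+M^{-L/10}\bigr).$$

*Proof.* Take two independent orbits $x$ and $x'$ for which $[a,b]$ is fast. Each of these events has probability at least $\frac12$.

The entries of the transfer matrix are, up to sign, the determinants $\det H$ with ends in $\{a,a-1\}$ and $\{b,b-1\}$. For each orbit choose the ends giving the largest one. By Pliss's lemma, fewer than $0.06L$ sites are then not regular. So at least half of the sites in the middle third are regular for both orbits. Averaging over such a site $i$ and summing over the choices of ends, it suffices to treat fixed $i$ and fixed ends.

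Lift both orbits to $[0,1)$. Exchange their parts $l>i$, together with the labels. The site $i$ is regular for both resulting sequences, and Lemma 3 turns them into orbits $y$ and $y'$, where $y$ has the past of $x$.

The four end values are merely permuted. By (14) and Lemma 3(b), the product of the two determinants changes by a factor $1+o(1)$. So the map $(x,x')\mapsto(y,y')$ has Jacobian $1+o(1)$. By Lemma 3(c) it is injective once the lifts of $y$ and $y'$ at $i$ and $i+1$ are specified, so its multiplicity is bounded.

Within $L/20$ of $a$, the orbits $x$ and $y$ differ by at most $M^{4-L/4}$. Hence $f(x)\le f(y)+M^{-L/10}$, and similarly $f'(x)\le f'(y')+M^{-L/10}$. Integrating the product of these inequalities proves the lemma. ∎

Call a time *bad* if it lies in an interval of length at most $N$ with $h>1/10$.

**Proposition 2.** *As $M\to\infty$, both $e_N$ and the probability that a given time is bad tend to zero, uniformly in $N$.*

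*Proof.* For fixed $n$ we have $e_n=o(1)$. Indeed, each $x_l$ is uniform, so with high probability $\log|v(x_l)|$ is close to $1$ throughout $[0,n]$. We now derive a quadratic inequality for $e_N$, assuming $e_N\le10^{-5}$.

*Step 1: deficits come from bad times.* Suppose that $i$ is not bad, and put $r_k=\Lambda(k,i-1)/\Lambda(k,i)$. Applying (7) to the times $k,k+1,i-1,i$ gives
$$r_k\le r_{k+1}+M^{2-0.9(2(i-k)-1)}\qquad(i-N\le k\le i-3).$$
Also $r_{i-2}\le M^{-1+d([i-2,i])}$. Summing, we find
$$\log\Lambda(k,i)-\log\Lambda(k,i-1)\ge1-d([i-2,i])-\log2\qquad(i-N\le k\le i-2).\tag{16}$$
Taking $k=0$ and summing over $i$ gives
$$e_N\le o(1)+2\,\mathbb P(\text{bad}).\tag{17}$$

*Step 2: pinned intervals are quadratically rare.* Put $\varepsilon_0=1/256000$. Fix $\alpha\le\min(\delta/200,\,10^{-7}\varepsilon_0)$, put $\alpha'=2^{-14}\alpha$, and fix a large integer $n_0$.

Let $J=[a,b]$ with $n_0\le|J|\le N$, and put $\ell=\lfloor\varepsilon_0|J|\rfloor$. Call $J$ *pinned* if $h(J)\le\alpha$ and both $[a-\ell,a+2\ell]$ and $[b-2\ell,b+\ell]$ have deficit greater than $\alpha\ell/2$. We show that
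$$\mathbb P(\text{a given time lies in a pinned interval})\le Ce_N^2+o(1).\tag{18}$$

A *block* is an interval whose length is a power of $256$. A block $I$ of length greater than one splits into $256$ equal children $I'$. Write $h=h(I)$ and $h'=h(I')$, and let a bar denote the average over children. With $\Phi(h)=3h-h^2$, put
$$\Gamma(I)=\Phi(h)-\overline{\Phi(h')}\ \ge\ \bigl(h-\overline{h'}\bigr)+\overline{(h'-h)^2}.$$
Both terms on the right are nonnegative. By stationarity, the sum of $\langle\Gamma\rangle$ over the block lengths up to $N$ telescopes, and it is at most $6e_N$.

Call a block of length $n\ge256$ *flanked* if two conditions hold. First, it is adjacent to a fast interval of length $kn\le N$, with $k$ an integer in $[100,1/\varepsilon_0]$. Second, the interval of length $4n$ centred at the far end of that fast interval has deficit at least $\alpha'n$. Define the stationary weight
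$$w(i)=h([i,i+1])+\sum_{n=256,\,256^2,\dots\le N}\Gamma([i,i+n])\,1_{[i,i+n]\text{ flanked}}.$$
Lemma 4 and Markov's inequality give $\langle w\rangle\le Ce_N^2+o(1)$. By the maximal inequality, (18) follows once we prove $\sum_{i\in3J}w(i)\ge|J|/C$ for pinned $J$, where $3J$ is the concentric triple of $J$.

Choose a block length $n$ with $8\ell\le n<2048\ell$. Consider a root block $I_0=[s,s+n]$ with $a-n/2\le s\le a-\ell$. It is flanked, through an interval contained in $J$. It contains $[a-\ell,a+2\ell]$, so $h_0=h(I_0)\ge4\alpha'$. Its last child lies in $J$ and has $h\le10^{-5}$.

Descend from $I_0$ through its children. Stop at a block if $|h-h_0|\ge2\alpha'$, or if $\Gamma\ge\alpha'^2/256$, or if its length is one.

At a block where we do not stop, every child has $|h'-h|\le\alpha'$. Applied at the root, this shows $h_0\le10^{-5}+\alpha'$ unless we stop at once. So every block where we do not stop has $2\alpha'\le h\le2\cdot10^{-5}$. Any $100$ consecutive children of it form a fast interval, and each child has $h'\ge\alpha'$. Consequently every visited block of length greater than one is flanked.

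At a block where we do not stop, we also have
$$\overline{(h'-h_0)^2}-(h-h_0)^2\le\Gamma .$$
Multiply by $|I|$ and sum over these blocks. This bounds the total length of the blocks stopped by the first rule. The blocks stopped by the second rule have $\Gamma\ge\alpha'^2/256$, and the remaining ones have length one and $h\ge2\alpha'$. Since the stopped blocks partition $I_0$,
$$n\le C\sum_{I\text{ visited, flanked}}|I|\,\Gamma(I)+C\sum_{[i,i+1]\subset I_0}h([i,i+1]).$$
Sum this over the choices of $s$, of which there are at least $n/4$. A given block $I$ occurs for at most $n/|I|$ of them. We obtain $\sum_{i\in3J}w(i)\ge n/C$, which proves (18).

*Step 3: bad intervals contain pinned intervals or cancellations.* Let $\mathcal B$ be the set of times $i$ that lie in a pinned interval or have $h([i,i+n_0])>\alpha$. By (18), $\mathbb P(i\in\mathcal B)\le Ce_N^2+o(1)$.

Suppose that $J=[a,b]$, with $n_0\le|J|\le N$, has $h(J)\le\alpha$ and is not pinned, say at its left end. Apply (7) in the form
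$$\Lambda(a-\ell,a+2\ell)\Lambda(a,b)\le\Lambda(a-\ell,b)\Lambda(a,a+2\ell)+\Lambda(a-\ell,a)\Lambda(a+2\ell,b).$$
The last term is at most $M^{|J|-\ell}$, which is less than half of the left side. Hence $d([a-\ell,b])\le d(J)+\alpha\ell/2+\log2$, and the extended interval still has $h\le\alpha$.

Now let $I=[a,b]$ have $h(I)>1/10$ and $n_1\le|I|\le N$, where $n_1\ge n_0/\alpha$ is large. For $i\in I\setminus\mathcal B$, we can extend $[i,i+n_0]$ repeatedly until it contains an end of $I$. So $d([a,i])$ or $d([i,b])$ is at most $2\alpha|I|$.

Assume that $\mathcal B$ has fewer than $\alpha|I|$ points in $I$. Let $i$ be the last time in $I$ with $d([a,i])\le2\alpha|I|$. Within $\alpha|I|+1$ steps after $i$ we reach either $b$ or a time outside $\mathcal B$. Therefore $d([i,b])\le D=5\alpha|I|$. With $m=\lfloor|I|/25\rfloor$ it follows that
$$\Lambda(a,b)\le M^{-2m}\Lambda(a,i)\Lambda(i,b).$$
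In particular, both factors on the right are at least $M^m$.

Take the solution with $\|u\|_i=1$ and $\|u\|_a=1/\Lambda(a,i)$. It satisfies $\|u\|_b\le M^{-2m}\Lambda(i,b)$. Applying (6) on $[a,i]$ and on $[i,b]$ gives
$$\|u\|_{i\pm m}\le2M^{D-m}\le M^{-(1-\delta)m}.$$
Thus $\mathcal V_m(i)$ occurs.

In either case, the stationary weight $1_{\mathcal B}(i)+\sum_{m\ge n_1/26}m\,1_{\mathcal V_m(i)}$ has sum at least $|I|/C$ over $I$. Intervals shorter than $n_1$ contribute $o(1)$ to the probability of a bad time. The maximal inequality and Proposition 1 give
$$\mathbb P(\text{bad})\le Ce_N^2+C\sum_{m\ge n_1/26}me^{-m}+o(1),\tag{19}$$
where $C$ does not depend on $n_1$.

*Step 4: conclusion.* By (17) and (19), $e_N\le Ce_N^2+\eta$ whenever $e_N\le10^{-5}$. Here $\eta$ can be made arbitrarily small by choosing first $n_1$ and then $M$ large. Moreover $|e_{N+1}-e_N|\le2/N$.

Fix $N_1$ with $2/N_1$ small compared with $10^{-5}$ and $1/C$. For large $M$ we have $e_N\le2\eta$ for $N\le N_1$. Induction on $N$ extends this to all $N$, and (19) gives the second assertion. ∎

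Since $\lambda\le2\ln M$ and $\langle\lambda\rangle=2(1-\lim e_N)\ln M$, Proposition 2 proves (3).

## IV. Deterministic diffusion

The displacement is $p_n-p_0=-\gamma S$, where
$$S=\sum_{i\in\mathcal I}(-1)^{i/2}\sin2\pi x_i,\qquad\mathcal I=\{0,2,\dots,2n-2\}.$$
We construct a function $Y$ for which $\langle SY\rangle$ and $\langle Y^2\rangle$ can both be estimated, and then use the Cauchy–Schwarz inequality. The device is in the spirit of the Cramér–Rao bound and of Stein's exchangeable pairs [12]. It needs no rate of decay of correlations.

*Choice of a window.* Let $N\ge100n$. By Proposition 2, with probability $1-o(1)$ an interval of length $N$ has $h=o(1)$ and neither of its ends is bad. By (16) and its time reverse, deleting the first or last step then lowers $\Lambda$ by a factor at least $M^{0.7}$.

Three entries of the transfer matrix are also entries of these shorter products. The fourth is therefore dominant. It is $\pm\det H$ for a window $[a,b]$ of length $N+1$, so $|\det H|\ge M^{(1-o(1))N}$.

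For this window and $c\in[0.98,0.99]$, define
$$Z_j=\sum_{a<l<j}M^{c(j-l)}\frac{\|t\|_l}{\|t\|_j}+\sum_{j<l<b}M^{c(l-j)}\frac{\|u\|'_l}{\|u\|'_j}.$$
Let $Z_j'$ be the same sum with an extra factor $|l-j|$ in each term.

Pliss's lemma with the rate $0.995$ shows that, at $c=0.99$, the average of $\mathbb P(Z_j>1)$ over the window is $o(1)$. By stationarity we can translate the window so that $\mathcal I$ lies in its middle half and
$$\frac1n\sum_{j\in\mathcal I}\mathbb P(Z_j>1)=o(1).\tag{20}$$
Since $Z_j$ increases with $c$, this holds for all $c\in[0.98,0.99]$. Moreover $\partial_cZ_j=Z_j'\ln M$, so $\int Z_j'\,1_{Z_j\le3}\,dc\le3/\ln M$. We can therefore fix $c$ so that
$$\frac1n\sum_{j\in\mathcal I}\langle Z_j'\,1_{Z_j\le3}\rangle\le1.\tag{21}$$

*Reversing one kick.* Fix a small $\rho>0$; from now on constants may depend on it. Let $\Sigma=\{\pm\frac14,\frac12\}$ modulo one. Suppose that $Z_i<4$ and that $x_{i-1},x_i,x_{i+1}$ are at distance greater than $\rho/4$ from $\Sigma$. Then $i$ is regular.

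Lift these three coordinates to $(-\frac12,\frac12)$. Replace $x_i$ by $-x_i$ and $m_i$ by $-m_i$. Since $v$ is even, $H$ is unchanged. Lemma 3 produces an orbit $T_ix$, which we call the *flip* of $x$ at $i$.

By Lemma 3(a,b), a flip changes every $Z_j$ by a factor $1+o(1)$ and every distance to $\Sigma$ by $o(1)$. It does not change the label at any other site of $\mathcal I$. Let $\Omega_i$ be the set where $Z_i<3$ and the three distances exceed $\rho/2$. Lemma 3(c) gives
$$T_iT_i=\mathrm{id}\ \text{ on }\Omega_i,\qquad T_iT_j=T_jT_i\ \text{ on }\Omega_i\cap\Omega_j .$$
By (15) and Lemma 3(b), the Jacobian of $T_i$ is
$$\mathcal J_i=\prod_l\frac{Q_l}{Q_l\circ T_i}=1+o(1).$$

Choose Lipschitz functions $\psi$ and $\zeta$ with values in $[0,1]$. The function $\psi$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The function $\zeta$ is even on the circle, vanishes within $\rho$ of $\Sigma$, and equals $1$ at distances beyond $2\rho$. Put
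$$\chi_i=\psi(Z_i)\,\zeta(x_{i-1})\zeta(x_i)\zeta(x_{i+1}),\qquad f_i=(-1)^{i/2}\chi_i\sin2\pi x_i,$$
$$Y_i=\tfrac12\bigl(f_i-\mathcal J_i\,f_i\circ T_i\bigr)\ \text{ on }\Omega_i,\qquad Y_i=0\ \text{ elsewhere}.$$
Then $Y_i=f_i+o(1)$. A change of variables gives, for every bounded function $F$, the exact identity
$$\langle FY_i\rangle=\tfrac12\langle f_i\,(F-F\circ T_i)\rangle.\tag{22}$$

*Correlation with the displacement.* Since $\sum_l\omega_l^i=o(1)$, we have
$$S-S\circ T_i=2(-1)^{i/2}\sin2\pi x_i+o(1),$$
uniformly in $n$. So (22) gives $\langle SY_i\rangle=\langle\chi_i\sin^22\pi x_i\rangle+o(1)$. With $Y=\sum_{i\in\mathcal I}Y_i$, Eq. (20) yields
$$\langle SY\rangle\ge n\bigl(\tfrac12-36\rho-o(1)\bigr).\tag{23}$$

*Near orthogonality.* We have $\langle Y_j^2\rangle\le\frac12+o(1)$. For $i\ne j$, Eq. (22) gives
$$\langle Y_iY_j\rangle=\tfrac12\langle f_i\,(Y_j-Y_j\circ T_i)\rangle .$$
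The integrand vanishes outside $\Omega_i\cap\Omega_j$. On that set we estimate how the flip at $i$ changes each ingredient of $Y_j$.

First, the coordinates $x_{j-1},x_j,x_{j+1}$ change by $O(\vartheta^{|i-j|})$. The $l$-th term of $Z_j$ changes by a relative amount $O(\vartheta^{1+\operatorname{dist}(i,[l,j])})$, where $[l,j]$ is the interval between $l$ and $j$. Summed over $i$, the changes of $f_j$ are therefore at most $C\vartheta(1+Z_j')$.

Second, since the flips commute, the change of $f_j\circ T_j$ is the change of $f_j$ evaluated at $T_jx$. The terms of $Z_j$ at that point are within a factor $1+o(1)$ of those at $x$. So the same bound holds.

Third, the change of $\ln\mathcal J_j$ is a sum over $l$ of mixed differences of $\ln Q_l$ at the four orbits $x$, $T_ix$, $T_jx$ and $T_iT_jx$. Pairing these orbits by flips at $j$ bounds the mixed difference by $2\vartheta^{1+|l-j|}$. Pairing them by flips at $i$ bounds it by $2\vartheta^{1+|l-i|}$. Hence
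$$|\ln\mathcal J_j-\ln\mathcal J_j\circ T_i|\le2\sum_l\vartheta^{1+\max(|l-i|,|l-j|)},$$
and the sum of this over $i$ is $O(\vartheta)$.

Combining the three estimates,
$$\sum_{i\ne j}|\langle Y_iY_j\rangle|\le C\vartheta\,\langle(1+Z_j')\,1_{Z_j\le3}\rangle .$$
By (21),
$$\langle Y^2\rangle\le n\bigl(\tfrac12+o(1)\bigr).\tag{24}$$

*End of the proof.* If $Y\ne0$, some site $i\in\mathcal I$ is regular. So $Y$ vanishes outside the set
$$W_N=\bigl\{\text{for some }i\in\mathcal I,\ \ \Lambda(i+1,i+1+l)\ge M^{0.97l}\ \text{ for all }0\le l\le N/5\bigr\}.$$
From (23), (24) and the Cauchy–Schwarz inequality,
$$\langle S^2\,1_{W_N}\rangle\ge\frac{\langle SY\rangle^2}{\langle Y^2\rangle}\ge n\,\frac{(\frac12-36\rho-o(1))^2}{\frac12+o(1)}.$$
The error terms are independent of $n$ and $N$. Choose $\rho$ small and then $M$ large, so that the right side is at least $(1-\varepsilon)n/2$.

Finally let $N\to\infty$ with $n$ fixed. The sets $W_N$ decrease to a set on which $\lambda\ge1.94\ln M$ almost everywhere. Up to a null set it is contained in $\mathcal C$. This proves (4) and completes the proof of the theorem. ∎

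## V. Conclusion

At every large kick strength, the chaotic orbits of the kicked Harper map occupy almost the whole fundamental domain, and their mean square displacement is at least $(1-o(1))\gamma^2n/2$ at all times. If the diffusion coefficient exists, it is at least the leading term of (2), up to this factor. If the chaotic component spreads like $n^\beta$, then $\beta\ge1$. Long-time correlations may enhance the transport, but they cannot reduce it by a fixed fraction.

The result has three limitations. We have not computed the threshold $\gamma_0$. Our error term is not shown to be smaller than the Bessel corrections in (2), which are of relative order $\gamma^{-1/2}$ and remain unproved at infinite time. Finally, we give no upper bound. Over the whole domain a linear upper bound is false whenever accelerator islands are present [1], and on $\mathcal C$ it would conflict with the anomalous diffusion observed there. Determining the exponent $\beta$ at such parameters remains open.
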